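\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}
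\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Ergodic covers with positive Lyapunov exponents]{On ergodicity of translation flows on $\Z^d$-covers with positive Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study directional flows on $\Z^d$-covers of compact translation surfaces. In genus at least three, for every surface outside finitely many proper affine invariant submanifolds of its stratum component, a connected $\Z$-cover is ergodic in almost every direction if and only if it has zero holonomy. The ergodic covers have positive Lyapunov exponent, so a conjecture of Fr\k{a}czek and Schmoll is false. We also treat $\Z^d$-covers, and show that the conjecture fails in genus two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Periodic translation surfaces}
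A \emph{$\Z^d$-periodic translation surface} is an unbranched $\Z^d$-cover $(\widetilde M_\gamma,\widetilde\omega_\gamma)$ of a compact translation surface $(M,\omega)$. It is encoded by a tuple $\gamma=(\gamma_1,\dots,\gamma_d)\in H_1(M,\Z)^d$: the endpoints of a lift of a loop $\zeta$ differ by the vector of intersection numbers $\langle\gamma,\zeta\rangle$. All covers in this paper are connected, which means that $\langle\gamma,\cdot\rangle$ maps $H_1(M,\Z)$ onto $\Z^d$.

We ask when the directional flow $(\widetilde\varphi^\theta_t)_{t\in\R}$ on the cover is ergodic, with respect to the infinite area measure, for almost every $\theta$. The \emph{holonomy} $\hol(\gamma)=(\int_{\gamma_i}\omega)_{i\le d}$ must vanish, since otherwise the orbits drift to infinity at linear speed, see \cite{HoW}. The other relevant invariant is the Lyapunov exponent
\[\lambda(\omega,\gamma_i)=\lim_{t\to\infty}\tfrac1t\log\|\gamma_i\|_{g_tr_\theta\omega}\ge0,\]
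the growth rate of the Hodge norm along the Teichm\"uller flow. It exists and takes the same value for a.e.\ $\theta$, see \cite{CE,FS}.

Ergodic periodic surfaces were found by Hubert and Weiss \cite{HuW} and by Ralston and Troubetzkoy \cite{RT}. Fr\k{a}czek and Schmoll obtained a general criterion.

\begin{theorem}[\cite{FS}]\label{thm:FS}
If $\lambda(\omega,\gamma_i)=0$ for $1\le i\le d$, then $(\widetilde\varphi^\theta_t)_{t\in\R}$ is ergodic for a.e.\ $\theta$.
\end{theorem}

In the opposite direction, Fr\k{a}czek and Ulcigrai \cite{FU} proved non-ergodicity in a.e.\ direction for $\Z$-covers of square-tiled surfaces of genus two and for wind-tree models. Fr\k{a}czek and Hubert \cite{FH} extended this to a criterion involving the number of positive exponents. The following converse of Theorem~\ref{thm:FS} was proposed in \cite{FS}.

\begin{conjecture}
If $d=1$ and $\lambda(\omega,\gamma)>0$, then $(\widetilde\varphi^\theta_t)_{t\in\R}$ is non-ergodic for a.e.\ $\theta$.
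\end{conjecture}

Ergodicity is also known for typical step cocycles over typical or linearly recurrent interval exchanges \cite{ABT,CR}. Those cocycles have additional discontinuities in generic position, which an unbranched cover does not have.

\subsection*{Ergodic covers with positive exponents}
We show that the typical behavior is the opposite of the conjectured one. Let $\cH$ be a connected component of a stratum of unit area Abelian differentials of genus $g\ge2$, and let $\nu$ be its Masur--Veech probability measure. By \cite{Fo,AV} the non-negative exponents of the Kontsevich--Zorich cocycle for $\nu$ satisfy $1=\lambda_1>\lambda_2>\dots>\lambda_g>0$. Put
\[\Lambda_d=\lambda_2+\dots+\lambda_{d+1}.\]
Call a subset of $\cH$ \emph{thin} if it is a finite union of proper affine invariant submanifolds. A thin set is closed, nowhere dense and $SL(2,\R)$-invariant.

\begin{theorem}\label{thm:main}
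Suppose that $1\le d\le g-2$ and $\Lambda_d<1$. There is a thin set $\cN\subset\cH$ such that for every $(M,\omega)\in\cH\setminus\cN$ and every connected $\Z^d$-cover with $\hol(\gamma)=0$, the flow $(\widetilde\varphi^\theta_t)_{t\in\R}$ is ergodic for a.e.\ $\theta$. Moreover, $\lambda(\omega,\gamma_i)>0$ for all $i$.
\end{theorem}

For $d=1$ the condition $\Lambda_d<1$ always holds. So in genus at least three, outside a thin set, zero holonomy is necessary and sufficient for ergodicity of a $\Z$-cover. This applies to every surface with dense orbit and to a dense set of square-tiled surfaces. In $\cH^{hyp}(4)$ only finitely many Teichm\"uller curves are excluded, by \cite{NW}. An example with $d=2$ is $\cH^{odd}(6)$, where $\Lambda_3=6/7$ by \cite{CM}. The covers of Theorem~\ref{thm:FS} lie over $\cN$, so the two theorems complement each other.

The bound $d\le g-2$ cannot be raised (Section~\ref{sec:comments}), but a weaker statement survives for $d=g-1$. Fix $\gamma$ on the topological surface, and let $\cL_\gamma$ be the set of marked surfaces in $\cH$ with $\hol(\gamma)=0$. It is cut out by linear equations in period coordinates, so it carries a Lebesgue measure class.

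\begin{theorem}\label{thm:crit}
Suppose that $d=g-1$ and $\Lambda_d<1$. There is a thin set $\cN$ such that, for every $\gamma$, the conclusions of Theorem~\ref{thm:main} hold for a.e.\ surface of $\cL_\gamma\setminus\cN$. If $g=2$, they hold for a.e.\ surface of $\cL_\gamma$.
\end{theorem}

On a square-tiled surface the kernel of $\hol$ has rank $2g-2$, so both theorems apply to non-empty families of $\Z$-covers.

\begin{corollary}
The Conjecture is false in every component of every stratum of genus $g\ge2$.
\end{corollary}

\subsection*{Reduction to sums of independent random vectors}
The proof of Theorem~\ref{thm:FS} uses almost periods along which the displacement in the cover stays bounded. With positive exponents the displacement is instead a sum of conditionally independent terms of exponentially growing size, as in a Bernoulli convolution. Ergodicity follows if the law of this sum overlaps its unit translates (Section~\ref{sec:towers}).

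We split the sum in two. The larger part has almost maximal entropy (Section~\ref{sec:entropy}). The Fourier transform of the smaller part decays exponentially (Sections~\ref{sec:lattice} and~\ref{sec:proof}). Together these facts make the convolution smooth.

This way of combining entropy and Fourier decay is due to Shmerkin \cite{Sh}, and conditioning to obtain a convolution appears in \cite{SSS}. The entropy bound uses transversality, as in \cite{PS}, and local entropy averages, as in \cite{HS}. The Fourier bound is an Erd\H{o}s--Kahane argument of the kind developed for weak mixing in \cite{AF,BS,AFS,ACF}.

\section{The Teichm\"uller flow and the Kontsevich--Zorich cocycle}\label{sec:KZ}

\subsection{Notation}
We write $x=(M,\omega)$, $g_t=\operatorname{diag}(e^t,e^{-t})$ and $h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and identify cohomology groups along orbits by parallel transport. Each $g_t$ with $t\ne0$ is ergodic for $\nu$. Let $\|\cdot\|_x$ be the Hodge norm on $H^1(M,\R)$, or its dual on $H_1(M,\R)$. When $x$ is understood, $\|\cdot\|_t$ and $\dist_t$ refer to $g_tx$. By \cite{Fo},
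\begin{equation}\label{eq:hodge}
\|v\|_{Bx}\le\|B\|\,\|v\|_x\quad\text{for }B\in SL(2,\R).
\end{equation}
The orthogonal splitting $H^1(M,\R)=\operatorname{span}(\re\omega,\im\omega)\oplus H^{(0)}_x$ is invariant, and the exponents on $H^{(0)}$ are $\pm\lambda_2,\dots,\pm\lambda_g$. Throughout, $1\le d\le g-1$ and $\kappa=\lambda_g/2$.

Given $\gamma$, put $u_i=\langle\gamma_i,\cdot\rangle$, $u=(u_1,\dots,u_d)$ and $U=\operatorname{span}(u_1,\dots,u_d)$. The $u_i$ form a basis of $U\cap H^1(M,\Z)$, and $\hol(\gamma)=0$ means that $U\subset H^{(0)}_x$. The basis identifies $U^*$ with $\R^d$. On $U^*$ we use the norms dual to the Hodge norms on $U$.

For $1\le k\le g-1$ let $\Gr_k$ be the bundle of $k$-planes in $H^{(0)}$. Let $J_t(x,W)$ be the logarithm of the factor by which $g_t$ expands the Hodge volume of $W$. Let $U_k^+(x)$ be the sum of the Oseledets lines with exponents $\lambda_2,\dots,\lambda_{k+1}$, and let $\hat\nu_k$ be the image of $\nu$ under $x\mapsto(x,U_k^+(x))$. Subsets of $\cH$ are identified with their preimages in $\Gr_k$.

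\subsection{Equidistribution of planes}
We use three known results.

\begin{theorem}[{\cite[Theorem~2.11]{EMM}}]\label{thm:EMM}
For $\phi\in C_c(\cH)$ and $\eps>0$ there is a thin set $\cN$ such that for every $x\notin\cN$ and all large $t$,
\[\Big|\frac1t\int_0^t\!\int_0^1\phi(g_rh_sx)\,ds\,dr-\int\phi\,d\nu\Big|<\eps.\]
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{EFW}}]\label{thm:EFW}
The algebraic hull of the $SL(2,\R)$-cocycle on $H^{(0)}$ over $(\cH,\nu)$ is $Sp(2g-2,\R)$.
\end{theorem}

\begin{theorem}[\cite{BEW}]\label{thm:BEW}
Let $SL(2,\R)$ act on a vector bundle over $(\cH,\nu)$, with log-integrable norms and with no non-zero proper measurable invariant subbundle. Every probability measure on the projectivized bundle that projects to $\nu$ and is invariant under $(g_t)$ and $(h_s)$ is carried by the top Oseledets subspace.
\end{theorem}

\begin{lemma}\label{lem:unique}
A probability measure on $\Gr_k$ that projects to $\nu$ and is invariant under $(g_t)$ and $(h_s)$ equals $\hat\nu_k$.
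\end{lemma}

\begin{proof}
By Theorem~\ref{thm:EFW}, the primitive part of $\bigwedge^kH^{(0)}$ is irreducible. Its top exponent is $\Lambda_k$. As $k\le g-1$, a $k$-plane $W$ meets some Lagrangian trivially, so it pairs non-degenerately with some isotropic $k$-plane. Hence the Pl\"ucker vector of $W$ has a non-zero primitive component. Theorem~\ref{thm:BEW}, applied to that component, gives $J_t(x,W)/t\to\Lambda_k$ almost surely. For a $(g_t)$-invariant measure, $W$ is almost surely a sum of Oseledets lines. Therefore $W=U_k^+(x)$.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\tau,\eps>0$ and let $\cO\subset\Gr_k$ be open with $\hat\nu_k(\cO)>1-\eps/100$. There is a thin set $\cN$ such that for every $(x,W)\in\Gr_k$ with $x\notin\cN$ and all large $n$,
\[\Leb\big\{s\in[0,1]:\#\{0\le j<n:g_{j\tau}h_s(x,W)\notin\cO\}>\eps n\big\}\le\tfrac1{100}.\]
\end{lemma}

\begin{proof}
Let $\mu_{x,W,n}$ be the law of $g_{j\tau}h_s(x,W)$ for uniformly chosen $j<n$ and $s\in[0,1]$. For a measure $\mu$ write $\bar\mu=\frac1\tau\int_0^\tau(g_t)_*\mu\,dt$. By Markov's inequality it suffices to find $\cN$ such that $\liminf_n\mu_{x,W,n}(\cO)>1-\eps/100$ for $x\notin\cN$.

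Suppose there is none. Applying Theorem~\ref{thm:EMM} to a dense sequence of test functions, we find measures $\mu_i=\mu_{x_i,W_i,n_i}$ with $n_i\to\infty$ such that $\limsup\mu_i(\cO)\le1-\eps/100$ and the projections of $\bar\mu_i$ converge to $\nu$. The $\mu_i$ are then tight, and any limit $\mu$ is $g_\tau$-invariant. The measure $\bar\mu$ is $(g_t)$-invariant, and it is $(h_r)$-invariant because $h_rg_th_s=g_th_{s+re^{-2t}}$. So $\bar\mu=\hat\nu_k$ by Lemma~\ref{lem:unique}. Since $\hat\nu_k$ is ergodic for $g_\tau$, extremality gives $\mu=\hat\nu_k$. As $\cO$ is open, this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $d\le g-2$ and $\eps>0$. For all large $\tau$ there is an open set $\cW\subset\cH$ with $\nu(\cW)>1-\eps$ such that for $x\in\cW$, every $d$-plane $U\subset H^{(0)}_x$ and every $z\in H^1(M,\R)\setminus U$,
\[\Leb\big\{\sigma\in[-1,1]:\dist_{g_\tau h_\sigma x}(z,U)\le4e^{\kappa\tau}\dist_x(z,U)\big\}<\eps.\]
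\end{lemma}

\begin{proof}
Let $k\in\{d,d+1\}$. We claim that
\begin{equation}\label{eq:unif}
\int_\cH\max_W\int_{-1}^1\big|\tfrac1\tau J_\tau(h_\sigma x,W)-\Lambda_k\big|\,d\sigma\,d\nu(x)\to0\quad\text{as }\tau\to\infty.
\end{equation}
Choose maximizers $W_\tau(x)$ measurably. The law of $g_th_\sigma(x,W_\tau(x))$, with $x$ distributed by $\nu$ and $\sigma\in[-1,1]$, $t\in[0,\tau]$ uniform, projects to $\nu$. Its limits are invariant under $(g_t)$ and $(h_s)$, so it converges to $\hat\nu_k$. We have $J_\tau=\int_0^\tau J_1\circ g_t\,dt+O(1)$ with $J_1$ bounded and continuous. Hence the mean of $\frac1\tau J_\tau(h_\sigma x,W_\tau(x))$ tends to $\Lambda_k$. By Oseledets' theorem, the positive part of $\max_W\frac1\tau J_\tau(\cdot,W)-\Lambda_k$ tends to $0$ in $L^1(\nu)$. These two facts give \eqref{eq:unif}.

Write $z=z'+z''$ with $z'=a\im\omega+a'\re\omega$ and $z''\in H^{(0)}_x$. At every point of the orbit, $\dist(z,U)^2=\|z'\|^2+\dist(z'',U)^2$. We have $\|z'\|_{g_\tau h_\sigma x}\ge e^\tau|a-\sigma a'|$. If $z'\neq0$, this exceeds $4e^{\kappa\tau}\|z'\|_x$ outside a set of $\sigma$ of measure $O(e^{(\kappa-1)\tau})$. If $z''\notin U$, then $\dist(z'',U)$ is the ratio of the volumes of $U+\R z''$ and $U$. By \eqref{eq:unif}, for most $x$ and uniformly in $(U,z'')$, it grows for most $\sigma$ at a rate close to $\Lambda_{d+1}-\Lambda_d=\lambda_{d+2}\ge2\kappa$. So the asserted inequality holds for all $(U,z)$ on a set of $x$ of measure tending to $1$. This set is open, by compactness of the set of pairs $(U,z\bmod U)$ with $\dist_x(z,U)=1$.
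\end{proof}

\section{Towers and a criterion for ergodicity}\label{sec:towers}

\subsection{Zippered rectangles}
For the facts recalled here see \cite{Ve,Yo}. Call $x$ \emph{regular} if it has no horizontal and no vertical saddle connection. Fix a rightward horizontal separatrix $S$ of a regular $x$. An initial segment $I$ of $S$ is \emph{admissible} if its right endpoint is joined to a singularity by a vertical segment missing the interior of $I$. The admissible intervals form a nested bi-infinite sequence, an orbit of the invertible Rauzy--Veech induction.

Each admissible interval presents $M$ as a union of rectangles, or \emph{towers}, indexed by an alphabet $\cA$, with widths $\ell_a$ and heights $q_a$. The presentation is described by a permutation $\pi$ and period coordinates $\ell+iy\in\mathbb C^\cA$. The pair $(\pi,y)$ is called the \emph{past}. It determines the heights and all earlier steps of the induction. Along the sequence, $\max_aq_a$ increases from $0$ to $\infty$ and at most doubles at each step.

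By \emph{level $t$} we mean the first presentation with $\max_aq_a\ge e^t$. Denote its interval, widths, heights and first return loops by $I(t)$, $\ell_a(t)$, $q_a(t)$ and $\xi_a(t)\in H_1(M,\Z)$. Then $q_a(t)<2e^t$, and level $t$ of $g_rx$ is level $t+r$ of $x$. The return loops of any transversal interval generate $H_1(M,\Z)$, and
\begin{equation}\label{eq:L}
L(v):=\int_M\re\omega\wedge v=\sum_a\ell_a(t)\,v(\xi_a(t))\quad\text{for }v\in H^1(M,\R).
\end{equation}
We need three properties.
\begin{itemize}
\item[(T1)] For $t\le t'$, each tower of level $t'$ is a stack of \emph{passages}, which are subrectangles of full height of towers of level $t$.
\item[(T2)] If $x$ has law $\nu$ and $S$ is chosen uniformly, then given the past of level $t$, the vector $\ell(t)$ is uniform on the simplex $\{\ell>0:\sum_a\ell_aq_a(t)=1\}$.
\item[(T3)] Fix finitely many levels. For a.e.\ $x$, their combinatorics is the same for all regular surfaces near $x$, and their widths and heights vary continuously.
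\end{itemize}
Property (T2) holds because $\nu$ comes from $d\ell\,dy$ and being level $t$ is a condition on the past alone. Property (T3) holds because finitely many steps of the induction are decided by strict inequalities.

Let $p\in M$ be a random point, distributed by area. For $t\le t'$ consider the vertical segment below $p$ that runs from the base of its level $t'$ tower to the base of its level $t$ tower. Closing it along $S$ gives a class $\zeta_{t,t'}\in H_1(M,\Z)$, and $\zeta_{t,t''}=\zeta_{t,t'}+\zeta_{t',t''}$. For $t\le t'\le t''$, the class $\zeta_{t',t''}$ is a sum of at most $2e^{t''}/\min_aq_a(t)$ loops $\xi_a(t)$. Therefore
\begin{equation}\label{eq:size}
\|\zeta_{t',t''}\|_t\le G(g_tx)\,e^{t''-t},\qquad G(x):=\max_S\frac{2\max_a\|\xi_a(0)\|_0}{\min_aq_a(0)}.
\end{equation}

\subsection{Conditional independence}
Fix $0<T<P$, and consider the levels $jP$ and $jP+T$ between two multiples $t_-<t_+$ of $P$. Put
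\[\zeta'_j=\zeta_{jP,\,jP+T},\qquad\zeta''_j=\zeta_{jP+T,\,(j+1)P}.\]
Let $\cV$ be the list of the towers containing $p$ at these levels. Prescribing $\cV$ and the passage of $p$ between each pair of consecutive levels defines a rectangle. Its area is $q_a(t_-)\ell_{a'}(t_+)$, where $a$ and $a'$ are the first and last entries of $\cV$. So, \emph{given $\cV$, the passages are independent and uniformly distributed}. In particular
\[X'=\sum_{t_-\le jP<t_+}u(\zeta'_j)\quad\text{and}\quad X''=\sum_{t_-\le jP<t_+}u(\zeta''_j)\]
are conditionally independent. Denote their conditional laws on $\Z^d$ by $\mu'$ and $\mu''$.

The next lemma is a form of the zero--two law, compare \cite{De}.

\begin{lemma}\label{lem:crit}
Let $x$ be regular with ergodic vertical flow. Suppose that for every standard basis vector $\be\in\Z^d$ and for arbitrarily large $t_-$ there is $t_+$ with
\[\EE\,\|(\delta_0-\delta_{\be})*\mu'*\mu''\|_{1}\le1.\]
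Then the vertical flow on $\widetilde M_\gamma$ is ergodic.
\end{lemma}

\begin{proof}
Let $F$ be the indicator of an invariant set. Label the lifts of $S$ by $k\in\Z^d$, compatibly with the deck group. Let $F_t(a,k)$ be the mean of $F$ over the lift of the level $t$ tower $a$ based on the $k$-th lift of $S$. Write $a_t$ for the level $t$ tower containing $p$. By invariance, $F$ has the same mean over a lifted tower and over each of its passages. Hence
\[F_{t_-}(a,k)=\EE\big[F_{t_+}(a_{t_+},k-X'-X'')\mid a_{t_-}=a\big].\]
Put $D_t(a)=\sup_k|F_t(a,k+\be)-F_t(a,k)|$. Since $0\le F\le1$, the hypothesis gives $\EE D_t(a_t)\le1/2$ for arbitrarily large $t$.

The mean of $F$ over a lifted tower is also its mean over the horizontal cross-section through a.e.\ point of the tower. These cross-sections shrink as $t\to\infty$, so the means converge to $F$ a.e.\ by Lebesgue's differentiation theorem. Suppose $F$ is not invariant under the deck translation $\be$. By ergodicity on $M$, $F$ then differs from its translate somewhere in the fiber of a.e.\ $p$. So $D_t(a_t)\to1$ a.e., a contradiction. Thus $F$ descends to $M$ and is constant.
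\end{proof}

\section{Entropy of the displacement}\label{sec:entropy}
In this section $\Lambda=\Lambda_d<1$. We first treat a bounded range of levels and the plane $U_d^+(x)$. The transversality comes from the fact that this plane depends affinely on the widths.

Let $\Theta=NP$, $t_-=0$ and $t_+=\Theta$. Obtain $\tilde p$ from $p$ by redrawing the passages that define $\zeta''_0,\dots,\zeta''_{N-1}$, independently and according to their conditional laws. Keep the other passages and the height inside the level $0$ tower. For $(x,U)\in\Gr_d$ let $Y=\sum_{0\le j<N}\zeta''_j|_U\in U^*$, and let $\tilde Y$ be the same sum for $\tilde p$.

\begin{proposition}\label{prop:window}
For every $T>0$ there is $P>T$ with the following property. For every $\eps\in(0,1)$ there are $\Theta=NP\ge1/\eps$ and an open set $\cO\subset\Gr_d$ with $\hat\nu_d(\cO)>1-\eps/100$ such that, for $(x,U)\in\cO$ with $x$ regular and for every $S$:
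\begin{itemize}
\item[(a)] $G(x)\le e^\Theta$, $J_\Theta(x,U)\le(\Lambda+\eps)\Theta$, and $\|v\|_\Theta\ge\|v\|_0$ for $v\in U$;
\item[(b)] $\|Y\|_\Theta\le e^{\eps\Theta}$ for a.e.\ $p$;
\item[(c)] $\EE\big[-\log\PP(\|Y-\tilde Y\|_0\le1\mid p)\big]\ge(\Lambda-\eps)\Theta$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Choice of $P$.} Let $e^{\phi(x)}$ be the least number of passages of a level $P$ tower through a level $T$ tower, over all pairs of towers and all $S$. Put $\phi(x)=0$ if this number is $0$. For a.e.\ $x$ the vertical flow is uniquely ergodic, so the number for the pair $(a,a')$ is asymptotic to $q_a(P)\ell_{a'}(T)$ as $P\to\infty$. The law of $e^{-P}\min_aq_a(P)$ does not depend on $P$. Hence $\phi/P\to1$ in measure. As $\phi\ge0$, we can fix $P$ with $\int\phi\,d\nu>\Lambda P$.

Fix an integer $R>(6d+6)/\eps$. Put $N=RK$ and $t_i=iKP$, so that $t_R=\Theta$. Take $U=U_d^+(x)$. We say that an event is \emph{likely} if its probability in (T2) tends to $1$ as $K\to\infty$. We will show that (a)--(c) are likely, with strict inequalities. There are finitely many $S$, and by (T3) the strict inequalities persist in a neighborhood of $(x,U)$. For (c) this uses that the condition $\|Y-\tilde Y\|_0>1$ is open. The union of these neighborhoods, for large $K$, is the required set $\cO$.

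\emph{Proof of (a) and (b).} By Oseledets' theorem and the invariance of $\nu$, it is likely that $J_\Theta(x,U)<(\Lambda+\eps)\Theta$ and that, for all $0\le i<R$, we have $G(g_{t_i}x)<e^{t_1}$ and $2\|v\|_{t_i}\le\|v\|_\Theta$ on $U$. This gives (a). By \eqref{eq:size} it also gives $\|Y\|_\Theta\le Ne^{2t_1}<e^{\eps\Theta}$.

\emph{Decomposition for (c).} For $1\le i\le R$ let $E_i$ be the event that the redrawn passages with $j\ge iK$ equal the original ones. By the ergodic theorem for $g_P$, it is likely that
\begin{equation}\label{eq:Ei}
\PP(E_i\mid p)\le\exp\Big(-\sum_{iK\le j<N}\phi(g_{jP}x)\Big)\le e^{-\Lambda(\Theta-t_i)}.
\end{equation}
For $2\le i\le R$ put $w_i=\sum_{j<iK}(\zeta''_j-\tilde\zeta''_j)$, and write $\im w=\int_w\im\omega$. On $E_i\setminus E_{i-1}$ the points $p$ and $\tilde p$ lie in different level $t_{i-1}$ passages of the same level $\Theta$ tower, and their heights in it differ by $\im w_i$.

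Call $p$ \emph{central} if, for each $2\le i\le R$, it is at vertical distance at least $e^{t_{i-2}}$ from the top and the bottom of its level $t_{i-1}$ tower. The other points have area at most $2e^{-t_1}\sum_ie^{t_{i-1}}|I(t_{i-1})|$. This tends to $0$ in probability, since the law of $e^t|I(t)|$ does not depend on $t$. Given $p$, the event $E_i$ is independent of $w_i$. So for central $p$,
\begin{equation}\label{eq:decomp}
\PP(\|Y-\tilde Y\|_0\le1\mid p)\le\PP(E_1\mid p)+\sum_{i=2}^R\PP(E_i\mid p)\,W_i(p),
\end{equation}
where
\[W_i(p)=\PP\big(|\im w_i|\ge e^{t_{i-2}},\ \|w_i|_U\|_0\le1\ \big|\ p\big).\]

\emph{Transversality.} We claim that it is likely that
\begin{equation}\label{eq:trans}
\EE W_i\le e^{-\Lambda t_i+(3d+1)t_1}.
\end{equation}
Replace $x$ by $g_{t_i}x$, so that level $t_i$ becomes level $0$. Given the level $0$ tower containing $p$, the law of the lower passages depends only on the past. Summing the resulting laws of $w_i$ over the towers gives a measure $m$ on $H_1(M,\Z)$ of mass $\#\cA$, determined by the past, with
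\[\EE W_i\le m\big\{w:|\im w|\ge e^{-2t_1},\ \|w|_U\|_{-t_i}\le1\big\}.\]

For $1\le l\le d$ the space $V_l=\R\im\omega\oplus U_l^+(x)$ consists of the classes that contract in backward time at rate at least $\lambda_{l+1}$. This rate can be read off from the norms $\max_a|v(\xi_a(-t))|$, which depend only on the past. Indeed, they differ from $\|v\|_{-t}$ by a factor that is a finite measurable function of $g_{-t}x$, and such a factor is subexponential along a set of times of density one. So we can choose $f_l\in V_l\setminus V_{l-1}$, where $V_0=\R\im\omega$, as measurable functions of the past.

The functional $L$ of \eqref{eq:L} vanishes on $H^{(0)}_x$, and $L(\im\omega)=1$. Hence
\[v_l:=f_l-\sigma_l\im\omega\in U_l^+(x),\qquad\text{where }\sigma_l=\sum_a\ell_a(0)f_l(\xi_a(0)).\]
The classes $\im\omega,f_1,\dots,f_d$ are independent and the $\xi_a(0)$ span homology. So $\ell\mapsto\sigma=(\sigma_1,\dots,\sigma_d)$ is an affine map of rank $d$ on the simplex in (T2). Given the past, $\sigma$ therefore has a density bounded by a finite number $D$, which depends on the past but not on $K$.

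By Oseledets' theorem it is likely that $\|v_l\|_{-t_i}\le e^{-\lambda_{l+1}t_i+t_1}$ for all $l$. In that case the two conditions on $w$ imply
\[\Big|\sigma_l-\frac{f_l(w)}{\im w}\Big|\le e^{-\lambda_{l+1}t_i+3t_1}\quad\text{for }1\le l\le d.\]
For fixed $w$ this has conditional probability at most $2^dDe^{-\Lambda t_i+3dt_1}$. Integrate against $m$ and apply Markov's inequality given the past. We find that \eqref{eq:trans} fails with probability at most $\int\min(1,2^d\#\cA\,De^{-t_1})\,d\nu+o(1)$, which tends to $0$. This proves the claim.

By \eqref{eq:trans}, $W_i(p)\le e^{-\Lambda t_i+(3d+2)t_1}$ outside a set of area $e^{-t_1}$. With \eqref{eq:Ei}, the right side of \eqref{eq:decomp} is then at most $Re^{-\Lambda\Theta+(3d+2)t_1}$ outside a set of area $o(1)$. The integrand in (c) is non-negative and $(3d+2)t_1<\eps\Theta/2$, so (c) follows.
\end{proof}

We now return to the plane $U$ of a cover. $\Ent$ denotes Shannon entropy.

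\begin{corollary}\label{cor:entropy}
There is $C_1$, depending only on $d$, with the following property. Take $P,\eps,\Theta,\cO$ as above, a regular $x$ and $\gamma$ with $\hol(\gamma)=0$. Fix $t_-=m\Theta\ge0$, and let $t_+=t=n\Theta$ with $n$ sufficiently large. Suppose that $g_{i\Theta}(x,U)\notin\cO$ for at most $\eps n$ indices $0\le i<n$. Then:
\begin{itemize}
\item[(i)] there is a set of at most $e^{(\Lambda+C_1\eps)t}$ points of $\Z^d$ containing all values of $X''$, $X'+X''$ and $X'+X''+\be$;
\item[(ii)] $\Ent(X''\mid\cV)\ge(\Lambda-C_1\eps)t$.
\end{itemize}
\end{corollary}

\begin{proof}
Call $i$ \emph{good} if $g_{i\Theta}(x,U)\in\cO$.

(i) By (a) and \eqref{eq:hodge}, $\|v\|_{i\Theta}\le e^{\eps t}\|v\|_t$ for $v\in U$ and $i\le n$. Also $J_t(x,U)\le(\Lambda+\eps+d\eps)t$. Let $\zeta$ be one of the classes $\zeta'_j,\zeta''_j$ with $i\Theta\le jP<(i+1)\Theta$. Apply \eqref{eq:size} at the last good index $i'\le i$, or at $i'=0$ if there is none. Since $i-i'\le\eps n$, we get $\|\zeta|_U\|_t=O(e^{2\eps t})$. So for large $n$ all the values lie in the $\|\cdot\|_t$-ball of radius $e^{3\eps t}$ in $U^*$. This ball contains the $\|\cdot\|_0$-ball of radius $e^{2\eps t}$. Hence its number of lattice points is at most $2^d$ times its volume, which is $O(e^{3d\eps t+J_t(x,U)})$.

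(ii) All entropies below are conditional on $\cV$, and $C$ denotes constants depending only on $d$. Let $\cQ_i$ be a grid of cubes of diameter $1$ in $U^*$ for the norm $\|\cdot\|_{i\Theta}$. Write $\Ent_i(Z)$ for the entropy of the cube $\cQ_i(Z)$ containing $Z$. Then
\begin{align*}
\Ent_i(X'')-\Ent_{i+1}(X'')={}&\Ent\big(\cQ_i(X'')\mid\cQ_{i+1}(X'')\big)\\
&-\Ent\big(\cQ_{i+1}(X'')\mid\cQ_i(X'')\big).
\end{align*}
The last entropy is at most $d\Theta+C$ by \eqref{eq:hodge}, and at most $C$ for good $i$ by (a).

Let $i\ge m$ be good, and let $Y_i$ be the part of $X''$ with $i\Theta\le jP<(i+1)\Theta$. Condition further on the independent remainder $X''-Y_i$. This does not increase entropy, and a translation changes $\Ent_i$ by at most $C$. So the first entropy on the right is at least $\Ent_i(Y_i)-\Ent_{i+1}(Y_i)-C$. By (c), $\Ent_i(Y_i)\ge(\Lambda-\eps)\Theta$. By (b), $\Ent_{i+1}(Y_i)\le d\eps\Theta+C$. Now sum over $m\le i<n$, using $\Ent(X'')\ge\Ent_m(X'')-\Ent_n(X'')$ and $\eps\Theta\ge1$.
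\end{proof}

\section{Distance to the integer lattice}\label{sec:lattice}
Fix $\gamma$ with $\hol(\gamma)=0$. We call $x$ \emph{$(c,\delta)$-nonresonant at time $t$} if every $\eta\in U$ with $\dist_0(\eta,U\cap H^1(M,\Z))\ge e^{-ct}$ satisfies
\[\Leb\{r\in[0,t]:\dist_r(\eta,H^1(M,\Z))\ge\delta\}\ge ct.\]

\begin{proposition}\label{prop:nonres}
There are $c,\delta>0$ and a thin set $\cN$, depending only on $\cH$ and $d$, such that for all large $t$
\[\Leb\{s\in[0,1]:h_sx\text{ is $(c,\delta)$-nonresonant at time }t\}\ge\tfrac9{10}\]
in each of the following cases:
\begin{itemize}
\item[(I)] $d\le g-2$, for every $x\in\cL_\gamma\setminus\cN$ without horizontal saddle connections;
\item[(II)] $d=g-1$, for a.e.\ $x\in\cL_\gamma\setminus\cN$.
\end{itemize}
Moreover, $\lambda(\omega,\gamma_i)>0$ for all $i$ and all $x\in\cL_\gamma\setminus\cN$.
\end{proposition}

\begin{proof}
\emph{Step 1. Constants and norms.} Put $\beta=\kappa/100$.

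In case (I) apply Lemma~\ref{lem:exp} with $\eps_0=\min(\beta/100,8^{-1/\beta})$. Choose $\tau\ge1$ so that $b=e^{2\tau}$ is an integer. Let $s_j=b^{-j}\lfloor b^js\rfloor$, and let $|\cdot|_j$ be the Hodge norm at $g_{j\tau}h_{s_j}x$. In case (II) put $\tau=1$ and $b=e^2$, and let $|\cdot|_j$ be the Hodge norm at $g_jh_sx$.

In both cases, by \eqref{eq:hodge}, $|\cdot|_j$ is within a factor $2$ of the Hodge norm at $g_{j\tau}h_sx$, and within a factor $b$ of $|\cdot|_{j+1}$. Let $\rho_j(z)$ be the $|\cdot|_j$-distance from $z$ to $U$. Choose $c'\in(0,\beta)$ so small that for large $n$
\begin{equation}\label{eq:count}
b^{12gc'n}\sum_{k\le c'n}\binom{n+1}{k}\le e^{n/4}.
\end{equation}

\emph{Step 2. Tame times.} By (T3) there are $C_0$ and an open set $\cK$ with $\nu(\cK)>1-c'/500$ on whose regular points the following holds for all $S$. The numbers $\ell_a(0),q_a(0)$ lie in $[1/C_0,C_0]$, and $\max_a|v(\xi_a(0))|$ is within a factor $C_0$ of $\|v\|_0$.

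Let $\cO'\subset\Gr_d$ be the open set where $\|v\|_{\tau'}>e^{\kappa\tau'}\|v\|_0$ for all non-zero $v$ in the plane. Here $\tau'$ is a multiple of $\tau$, so large that $\hat\nu_d(\cO')>1-\kappa c'/2000$.

Let $n=\lfloor t/\tau\rfloor$. Apply Lemma~\ref{lem:equi} to $\cK$ and, in case (I), to $\cW$ with step $\tau$, and to $\cO'$ with step $\tau'$. This defines $\cN$. Discard a set of $s$ of measure at most $3/100$. For the remaining $s$, the proportions of steps outside $\cK$, $\cW$ and $\cO'$ are at most $c'/5$, $\beta$ and $\kappa c'/20$. By \eqref{eq:hodge}, for large $n$,
\begin{equation}\label{eq:grow}
|v|_j\ge e^{\kappa\tau n/4}|v|_0\quad\text{for }v\in U\text{ and }n/2\le j\le n.
\end{equation}
The rotation $r_\theta$ is a fixed lower triangular matrix times $h_s$ with $s=\pm\tan\theta$, so \eqref{eq:grow} proves the last assertion of the proposition.

Put $A=4e^{2\tau'}$. Call $j$ \emph{tame} if $g_{j\tau}h_sx\in\cK$ and $|v|_i\le A|v|_j$ for all $0\le i\le j$ and $v\in U$. We claim that at most $c'n/2$ times in $[0,n]$ are not tame.

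Put $Q_0=0$. Let $Q_{k+1}=\max(0,Q_k-\kappa)$ if the $k$-th step of length $\tau'$ starts in $\cO'$, and $Q_{k+1}=Q_k+1$ otherwise. The number of $k$ with $Q_k>0$ is at most $1+1/\kappa$ times the number of steps starting outside $\cO'$. So these $k$ have proportion at most $c'/10$. If $Q_k=0$, no vector of $U$ is longer at an earlier multiple of $\tau'$ than at time $k\tau'$. The norm condition then holds whenever $k\tau'\le j\tau<(k+1)\tau'$. This proves the claim.

At a tame time $j$, every non-zero integer class has $|z|_j\ge\sigma_0:=1/(2C_0)$.

\emph{Step 3. Resonance produces a code.} Let $\delta_0>0$ be sufficiently small in terms of $\cH,b,A$ and $C_0$. Put $\delta=\delta_0e^{-\tau}/2$ and $c=c'/4$. Suppose that $s$ was not discarded and that $\eta$ violates nonresonance for $h_sx$ at time $t$. Translating $\eta$ by $U\cap H^1(M,\Z)$, we may assume that $|\eta|_0$ is bounded in terms of $x$ and $\gamma$.

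Call $j\in[0,n]$ \emph{near} if it is tame and $|\eta-z_j|_j<\delta_0$ for some $z_j\in H^1(M,\Z)$. If there is no such $z_j$, then $\eta$ stays $\delta$-far from the lattice during $[j\tau,(j+1)\tau]$. Hence all but at most $c'n$ times are near. By \eqref{eq:grow} and the assumption on $\eta$, we have $z_j\notin U$ at all near times $j\ge n/2$.

Add a fictitious near time $-\lceil c'n\rceil-1$, with class $0$. For successive near times $i<j$ we claim that
\begin{align}
|z_j-z_i|_j&\le2b^{j-i}\delta_0,\label{eq:jump}\\
\rho_j(z_j)&\ge\tfrac12\sigma_0b^{-(j-i)}\quad\text{if }z_j\ne z_i\text{ and }z_j\notin U.\label{eq:start}
\end{align}
If $i$ is fictitious, both hold for large $n$, because $|\eta|_0$ is bounded and $\rho_0$ is bounded below on $H^1(M,\Z)\setminus U$. Otherwise \eqref{eq:jump} is the triangle inequality. For \eqref{eq:start}, write $\eta-z_j=v+v'$ with $v\in U$ and $v'$ orthogonal to $U$ for $|\cdot|_j$. Then $|v|_j<\delta_0$ and $|v'|_j=\rho_j(z_j)$. Since $i$ and $j$ are tame,
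\[\sigma_0\le|z_j-z_i|_i\le\delta_0+A\delta_0+b^{j-i}\rho_j(z_j),\]
which gives \eqref{eq:start}. Note that \eqref{eq:jump} forces $z_j=z_i$ when $j=i+1$.

A \emph{spell} is a maximal string of successive near times in $[0,n]$ with the same class $z$. It is \emph{late} if it contains a time $\ge n/2$, and then $z\notin U$. For a late spell, write $j$ and $j'$ for its first and last times and $i$ for the near time preceding $j$. As $j-i\ge2$ and at most $c'n$ times are not near, summation over the late spells gives
\begin{equation}\label{eq:spells}
\sum(j-i)\le4c'n,\qquad\sum(j'-j)\ge n/2-3c'n.
\end{equation}

At time $j$, list $H^1(M,\Z)$ by increasing norm, breaking ties by a fixed rule. Use the norm $|\cdot|_j$ in case (I), and the norm $\max_a|v(\xi_a(j))|$ of $h_sx$ in case (II). The \emph{code} of $\eta$ consists of the set of near times and the positions of the increments $z_j-z_i$ in these lists. By \eqref{eq:jump} and a packing argument, the position is $1$ if $j=i+1$. Otherwise it is at most $(1+2b^{j-i-1})^{2g}\le b^{4g(j-i-1)}$. Since $\sum(j-i-1)\le3c'n$ over all successive near times, \eqref{eq:count} shows that the code belongs to a fixed family of at most $e^{n/4}$ codes.

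A code determines its spells. It also defines classes $z_j$ for \emph{every} value of the parameter, using only the lists up to time $j$.

\emph{Step 4. Case (I).} Let $\cF_k$ be generated by $s_k$, and fix a code. The classes $z_k$ and the functions $\rho_k$ are $\cF_k$-measurable. Call a near time $k<n$ of the code a \emph{failure} if
\begin{itemize}
\item $z_k\notin U$ and $\rho_{k+1}(z_k)<e^{\kappa\tau}\rho_k(z_k)$, and
\item the $\cF_k$-atom of $s$ contains some $s^*$ with $g_{k\tau}h_{s^*}x\in\cW$.
\end{itemize}
This event is $\cF_{k+1}$-measurable. We have $g_{(k+1)\tau}h_sx=g_\tau h_\sigma g_{k\tau}h_{s^*}x$, where $\sigma=b^k(s-s^*)$ is uniform on a unit subinterval of $[-1,1]$. So by Lemma~\ref{lem:exp} a failure has probability at most $\eps_0$ given $\cF_k$. The probability that some code has at least $\beta n$ failures is therefore at most $e^{n/4}2^n\eps_0^{\beta n}\le e^{n/4}4^{-n}$. Discard these $s$ too.

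Suppose a remaining $s$ admits $\eta$ as in Step 3. Consider $\Sigma=\sum\log(\rho_{j'}(z)/\rho_j(z))$, summed over the late spells. Since $\rho_{j'}(z)<\delta_0\le\sigma_0/2$, \eqref{eq:start} and \eqref{eq:spells} give $\Sigma\le8\tau c'n\le0.08\,\kappa\tau n$.

On the other hand, each step $k\to k+1$ inside a late spell contributes at least $-2\tau$. It contributes at least $\kappa\tau$ unless $k$ is not near, or $g_{k\tau}h_sx\notin\cW$, or $k$ is a failure. There are at most $3\beta n$ such exceptions, so
\[\Sigma\ge\kappa\tau(n/2-6\beta n)-6\tau\beta n\ge0.3\,\kappa\tau n.\]
This contradiction settles case (I).

\emph{Step 5. Case (II).} Here we first let the surface vary in $\cL_\gamma$. The measure class of $\cL_\gamma$ is $SL(2,\R)$-invariant, so a.e.\ surface in it is regular. Fix the past of level $0$ and the vectors $u(\xi_a(0))$. The conditional measure class is that of the uniform measure on the polytope $\Delta_0$, where
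\[\Delta_j=\Big\{\ell>0:\ \sum_a\ell_aq_a(j)=1,\ \sum_a\ell_a\,u(\xi_a(j))=0\Big\}.\]
Let $\cF_j$ be generated by the Rauzy--Veech path up to level $j$. The induction is linear and level $j$ is a stopping time. So $\ell(j)$ identifies each atom of $\cF_j$ affinely with the corresponding polytope $\Delta_j$. For a fixed code, the classes $z_j$ are $\cF_j$-measurable.

For a class $z$, let $\rho_j^*(z)$ be $e^j$ times the supremum, over the atom, of the absolute value of the affine function $L(z)$ from \eqref{eq:L}. At a tame time, $\rho_j^*(z)$ and $\rho_j(z)$ agree up to a factor depending only on $C_0$ and $\cH$. Indeed, $e^j\Delta_j$ is then bounded and contains a point with all coordinates at least $1/C_0$. So the cone over it contains a ball of definite radius around this point in the annihilator of $\{(v(\xi_a(j)))_a:v\in U\}$. Hence $\rho_j^*(z)$ is comparable to the Euclidean distance from $(z(\xi_a(j)))_a$ to that subspace, and thus to $\rho_j(z)$.

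By \eqref{eq:start}, each late spell of a code produced in Step 3 therefore satisfies
\begin{equation}\label{eq:event}
\rho^*_j(z)\ge C^{-1}b^{-(j-i)}\quad\text{and}\quad\rho^*_{j'}(z)\le C\delta_0,
\end{equation}
with $C$ independent of $\delta_0$. This event is $\cF_{j'}$-measurable. It implies that $|L(z)|$ is at most $C^2\delta_0b^{j-i}e^{-(j'-j)}$ times its supremum over the $\cF_j$-atom. For a non-zero affine function $f$ on a convex body, the set $\{|f|\le\eps\sup|f|\}$ has relative volume $O(\eps)$, with a constant depending only on the dimension. So for small $\delta_0$, the event \eqref{eq:event} has probability at most $b^{j-i}e^{-(j'-j)}$ given $\cF_j$.

For a code satisfying \eqref{eq:spells}, the probability that \eqref{eq:event} holds for all late spells is at most $e^{11c'n-n/2}\le e^{-n/3}$. There are at most $e^{n/4}$ codes. By Borel--Cantelli, for a.e.\ surface in $\cL_\gamma$ no such code occurs once $n$ is large. By Fubini's theorem, for a.e.\ $x\in\cL_\gamma$ the same is true of $h_sx$ for a.e.\ $s$. So the measure of the undiscarded $s$ admitting an $\eta$ as in Step 3 tends to $0$.
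\end{proof}

\section{Ergodicity of translation flows on the covers}\label{sec:proof}

\subsection{Fourier coefficients}
\begin{lemma}\label{lem:fourier}
For every $\eps>0$ there are $T,C_2>0$ and an open set $\cX\subset\cH$ with $\nu(\cX)>1-\eps$ such that for regular $x\in\cX$, every $S$ and every $\eta\in H^1(M,\R)$,
\[\Big|\EE\big[e^{2\pi i\eta(\zeta_{0,T})}\mid a,a'\big]\Big|\le\exp\big(-\dist_0(\eta,H^1(M,\Z))^2/C_2\big).\]
Here $a$ and $a'$ are any prescribed towers of levels $0$ and $T$.
\end{lemma}

\begin{proof}
Let $x$ be regular. Consecutive passages of $a'$ through $a$ have classes that differ by a first return loop to the base of $a$. By minimality, for large $T$ every such loop occurs in every tower $a'$. So the differences $w$ of the possible values of $\zeta_{0,T}$ generate $H_1(M,\Z)$. It follows that $\dist_0(\eta,H^1(M,\Z))\le C\max_w\dist(\eta(w),\Z)$ for some $C=C(x,T)$.

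If there are $k$ passages, the squared modulus in the lemma is the mean of $\cos2\pi\eta(w)$ over the $k^2$ pairs of passages. It is therefore at most $1-8k^{-2}\max_w\dist(\eta(w),\Z)^2$. By (T3), $C$ and $k$ are locally bounded near a.e.\ such $x$. Choose first $T$ and then $C_2$ large.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:crit}}
We choose the constants in the following order.
\begin{itemize}
\item Take $c,\delta$ from Proposition~\ref{prop:nonres}.
\item Take $T,C_2,\cX$ from Lemma~\ref{lem:fourier}, with $\nu(\cX)>1-c/200$.
\item Take $P$ from Proposition~\ref{prop:window}.
\item Put $c_1=\min\big(c/2,\ c\delta^2e^{-2P}/(4PC_2)\big)$ and $\eps=c_1/(20C_1)$, where we may assume $C_1\ge1$.
\item Take $\Theta$ and $\cO$ from Proposition~\ref{prop:window} for this $\eps$.
\end{itemize}
Let $\cN$ be the union of the thin set of Proposition~\ref{prop:nonres} and those given by Lemma~\ref{lem:equi} for $\cX$ with step $P$ and for $\cO$ with step $\Theta$. It depends only on $\cH$ and $d$.

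Let $x\notin\cN$ have no horizontal saddle connection and satisfy the conclusion of Proposition~\ref{prop:nonres}. For each large $t=n\Theta$, a set of $s\in[0,1]$ of measure at least $1/2$ has these three properties:
\begin{enumerate}
\item $h_sx$ is $(c,\delta)$-nonresonant at time $t$;
\item $g_{jP}h_sx\notin\cX$ for at most $ct/(2P)$ indices $0\le j<t/P$;
\item $g_{i\Theta}h_s(x,U)\notin\cO$ for at most $\eps n$ indices $0\le i<n$.
\end{enumerate}
Hence the set of $s$ having them for infinitely many $n$ has measure at least $1/2$. Fix such an $s$ for which $h_sx$ is regular and has ergodic vertical flow. By \cite{KMS} this excludes only a null set. We check the hypothesis of Lemma~\ref{lem:crit} for $h_sx$, with any $t_-=m\Theta\ge0$ and with $t_+=t$ large satisfying (1)--(3).

Let $\alpha\in\R^d$ and $\eta=\sum_i\alpha_iu_i$. If $\eta$ is within $e^{-ct}$ of $U\cap H^1(M,\Z)$, then $|1-e^{2\pi i\alpha\cdot\be}|=O(e^{-ct})$. Otherwise, by (1) and \eqref{eq:hodge}, at least $ct/P$ indices $j<t/P$ satisfy $\dist_{jP}(\eta,H^1(M,\Z))\ge\delta e^{-P}$. By (2), at least $ct/(3P)$ of them also satisfy $jP\ge t_-$ and $g_{jP}h_sx\in\cX$. The Fourier transform $\widehat{\mu'}(\alpha)$ is the product over $j$ of the conditional expectations of $e^{2\pi i\eta(\zeta'_j)}$. So Lemma~\ref{lem:fourier} gives, for every value of $\cV$,
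\begin{equation}\label{eq:decay}
\sup_\alpha\,|1-e^{2\pi i\alpha\cdot\be}|\,|\widehat{\mu'}(\alpha)|\le e^{-c_1t}.
\end{equation}

Put $Z=e^{(\Lambda_d+C_1\eps)t}$. By Corollary~\ref{cor:entropy}(i), $\mu''$ has at most $Z$ atoms, so the negative part of $\log(Z\mu''(X''))$ has mean at most $1$. By Corollary~\ref{cor:entropy}(ii), its positive part then has mean at most $2C_1\eps t+1$. Split $\mu''=\mu''_1+\mu''_2$, where $\mu''_2$ consists of the atoms of mass greater than $e^{c_1t}/Z$. Markov's inequality gives
\[\EE\|\mu''_2\|_1\le\frac{2C_1\eps t+1}{c_1t}\le\frac14.\]
For the other part, $\|\mu''_1\|_2^2\le e^{c_1t}/Z$. By Corollary~\ref{cor:entropy}(i), Cauchy--Schwarz, Plancherel and \eqref{eq:decay},
\[\|(\delta_0-\delta_{\be})*\mu'*\mu''_1\|_1\le Z^{1/2}e^{-c_1t}\|\mu''_1\|_2\le e^{-c_1t/2}.\]
Thus $\EE\|(\delta_0-\delta_{\be})*\mu'*\mu''\|_1\le\frac12+e^{-c_1t/2}\le1$. By Lemma~\ref{lem:crit}, the vertical flow on the cover of $h_sx$ is ergodic.

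So the ergodic parameters $s$ fill at least half of $[0,1]$. Apply this to countably many surfaces $g_rh_{s_0}x$, using $h_sg_rh_{s_0}=g_rh_{s_0+se^{-2r}}$. This is legitimate for every $x\notin\cN$ without horizontal saddle connections if $d\le g-2$, and for a.e.\ $x\in\cL_\gamma\setminus\cN$ if $d=g-1$. We find that the ergodic parameters fill at least half of every interval with rational endpoints. By Lebesgue's density theorem they have full measure in $\R$.

The vertical flow of $h_sx$ is a rescaling of the flow on $x$ in the direction $(-s,1)$. A rotation removes horizontal saddle connections and preserves $\cN$. Positivity of the exponents is part of Proposition~\ref{prop:nonres}. This proves Theorem~\ref{thm:main} and the first assertion of Theorem~\ref{thm:crit}.

Finally let $g=2$ and $d=1$, so that $\Lambda_d=\lambda_2<1$. Suppose an affine invariant submanifold contains a subset of $\cL_\gamma$ of positive measure. Then its tangent space contains all relative classes that vanish on $\gamma$. Its image in absolute cohomology is symplectic by \cite{AEM} and contains a hyperplane, so it is everything. Hence the submanifold is $\cH$. Therefore $\cN$ meets $\cL_\gamma$ in a null set. \qed

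\subsection{Some comments on Theorem~\ref{thm:main}}\label{sec:comments}
The theorem is false for $d\ge g-1$, because of the obstruction found in \cite{FU,FH}. Square-tiled surfaces are dense in $\cH$. Outside a thin set they have $g-1$ positive exponents on $H^{(0)}$, by the continuity of exponents \cite[Theorem~2.8]{BEW}. For such a surface and a.e.\ direction, the stable space $E^-\subset H^{(0)}$ has dimension $g-1$ and contains no non-zero integer class. Its elements define cocycles with bounded sums \cite[Theorem~4.4]{FH}, hence coboundaries.

If $d\ge g-1$, then either $U\cap E^-\ne0$ or $U\oplus E^-=H^{(0)}$. In the second case $H^{(0)}$ contains an integer class outside $U$. In both cases some $\eta\in U\setminus H^1(M,\Z)$ lies in $E^-+H^1(M,\Z)$. Then $e^{2\pi i\eta}$ is a multiplicative coboundary, which gives a non-constant invariant function on the cover. The same examples show that ``almost every'' cannot be replaced by ``every'' in Theorem~\ref{thm:crit}.

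Our results do not classify all ergodic covers. The set $\cN$ is not explicit, and over it both behaviors occur, by Theorem~\ref{thm:FS} and \cite{FU}. We do not know whether the condition $\Lambda_d<1$ is necessary when $d\ge2$. Nor do we know whether, in genus two, the branched covers of tori are the only exceptions in Theorem~\ref{thm:crit}.

\end{document}
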